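# THE COULOMB BRANCH AS THE DERIVED CENTRE OF CHIRAL DIFFERENTIAL OPERATORS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Butson constructed an action of the Coulomb branch algebra of a gauge theory $(G,N)$ on the chiral differential operators on $N/G$. Costello and Gaiotto had predicted more: the Coulomb branch algebra should be the entire derived centre of this vertex algebra. We prove that Butson's action map is an isomorphism for a class of non-abelian theories. The class contains superconformal QCD for $SL_n$ and $Sp_{2n}$ in every rank, and for $G_2$, $E_6$ and $E_7$. When $G$ is simply connected and the matter is a sum of two isomorphic symplectic representations, the map is an isomorphism exactly when the theory is good. The underlying computation of the derived centre also allows non-cotangent matter and boundary fermions.

## CONTENTS

1. Introduction
2. Chiral homology and the derived centre
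3. Local cohomology on the stack of bundles
4. Localization of the BRST complex
5. The derived centre and the Coulomb branch

# 1. INTRODUCTION

Sections 1.1 and 1.2 describe the problem and what is known about it. The results are stated in Section 1.3, and Section 1.4 outlines the proof.

## 1.1. Background: Coulomb branches and boundary vertex algebras

Braverman, Finkelberg and Nakajima [BFN18] attach a graded Poisson algebra $A(G,N)$ to a reductive group $G$ and a representation $N$. Its spectrum is the Coulomb branch of a three dimensional $\mathcal N=4$ gauge theory. Costello and Gaiotto [CG18] attach a vertex algebra to the same theory, by BRST reduction of free fields. They conjecture that $A(G,N)$ is the self-Ext algebra of its vacuum module, provided the theory flows to a conformal one. We call this Ext algebra the *derived centre*.

When the trace form of $N$ is the Killing form, the vertex algebra is $\mathcal D^{\rm ch}(N/G)$. In this case Butson [But20, Theorems 1.4.3 and 17.0.15] constructs an action of the Coulomb branch on it. This gives a homomorphism $\Theta$ from $A(G,N)$ to the derived centre. Whether $\Theta$ is injective or surjective is left open there.

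## 1.2. Review of earlier work

Costello, Creutzig and Gaiotto [CCG18] test the conjecture, mostly on abelian examples, and sketch a general argument. Module categories for abelian theories are studied in [BCDN23].

For non-abelian groups, the strongest result we know is due to Arakawa, Dai and Song [ADS26]. Under geometric hypotheses which cover QCD for $SL_n$ and $Sp_{2n}$, they prove that the BRST cohomology lies in degree zero and that every finitely strongly generated module is a sum of vacuum modules. In particular $\mathrm{Ext}^1$ of the vacuum vanishes. The monopole operators lie in higher Ext groups, and we compute all of these.

## 1.3. Overview of results

Throughout, $G$ is a simply connected semisimple group over $\mathbb C$, with maximal torus $T$ and Killing form $\kappa$. Put $H=H^\bullet(BG)$. For a coweight $\mu$, let $L_\mu$ be its centralizer and $\mathrm{Fl}_\mu$ the corresponding partial flag variety.

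Fix a representation $M=M_{\bar0}\oplus M_{\bar1}$, with $M_{\bar0}$ symplectic and $M_{\bar1}$ orthogonal, such that
$$\mathrm{tr}_{M_{\bar0}}(\xi\eta)-\mathrm{tr}_{M_{\bar1}}(\xi\eta)=2\kappa(\xi,\eta).\tag{1.3.1}$$
Let $C$ be the relative BRST complex of the free fields valued in $M$, and $Z$ its derived centre. It is a graded $H$-algebra; see Section 2. For $M=T^*N$, condition (1.3.1) is the Tate hypothesis of [But20], and $C$ is $\mathcal D^{\rm ch}(N/G)$.

For a representation $E$, put $h_E(\mu)=\sum_\chi\max(\chi(\mu),0)$, summed over the weights of the even part of $E$. Define
$$2\Delta(\mu)=h_M(\mu)-2h_{\mathfrak g}(\mu).$$
We call the theory *good* if $\Delta(\mu)>0$ for all $\mu\neq0$.

*Definition* 1.3.1. A *positive half* of $M$ is a $G$-stable symplectic subspace $M'\subset M_{\bar0}$ whose trace form is $\kappa$, such that $\delta:=h_{M'}-h_{\mathfrak g}$ is positive on nonzero coweights.

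*Theorem* 1.3.2. If $M$ has a positive half, then $Z$ is a free $H$-module with finite dimensional graded pieces. Its Poincaré series is given by the monopole formula:
$$P_s(Z)=\sum_{\mu\ \mathrm{dominant}}s^{2\Delta(\mu)}P_s(BL_\mu).$$

*Theorem* 1.3.3. Let $M=T^*N$.

1. If $M$ has a positive half, then $\Theta:A(G,N)\to Z$ is an isomorphism of graded algebras.
2. If the theory is not good, then $A(G,N)$ and $Z$ are not isomorphic even as graded vector spaces.
3. If $M\cong M'\oplus M'$ as symplectic representations, then $\Theta$ is an isomorphism if and only if the theory is good.

Part (1) applies to $SL_n$ with $2n$ flavours, to $Sp_{2n}$ with $2n+2$ flavours, and to $(G_2,\mathbf 7^{\oplus4})$, $(E_6,\mathbf{27}^{\oplus4})$ and $(E_7,\mathbf{56}^{\oplus3})$; see Section 5.3. Theorem 1.3.2 continues to apply when any further matter is added to these theories, together with fermions which restore (1.3.1).

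*Warning* 1.3.4. We do not prove the conjecture for all good theories. Theorem 1.3.2 and Theorem 1.3.3(2) are independent of [But20]. The statements about $\Theta$ take its construction from that paper, in the form recalled in Section 5.2.

## 1.4. Overview of the proof

The derived centre is dual to the chiral homology of $C$ on $\mathbb P^1$. In degree one, a duality of this kind is the subject of [CEGH24]. Following the physical picture of [Gai16], we compare this chiral homology with de Rham cohomology on $\mathrm{Bun}_G(\mathbb P^1)$. The strata of that stack give the terms of the monopole formula, as in [Nak16].

The difficulty is that $\mathrm{Bun}_G$ is not quasi-compact. On each finite step of the PBW filtration, the comparison follows from the methods of [Tel98, TW09]. One must then exchange the union over the filtration with the limit over open substacks. The positive half makes this possible. Its currents have critical level, and the central Sugawara operator yields a degree bound which is uniform in all the remaining fields.

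# 2. CHIRAL HOMOLOGY AND THE DERIVED CENTRE

In this section we define $Z$ and express it through chiral homology.

## 2.1. Conventions

Let $X=\mathbb P^1$, with spin structure $\mathcal O(-1)$, and let $x$ be the point $t=0$.

Let $V$ be the vertex superalgebra generated by free fields of weight $\frac12$ valued in $M$. By (1.3.1), its $\mathfrak g$-currents have level $-\kappa$. Let $\tilde C$ be the tensor product of $V$ with the ghost system, with BRST differential $Q$. The ghosts $b,c$ have degrees $-1,1$ and weights $1,0$.

An element is *basic* for a Lie subalgebra of $\mathfrak g((t))$ if it is killed by $b(\xi)$ and $[Q,b(\xi)]$ for all $\xi$ in that subalgebra. The $\mathfrak g$-basic elements of $\tilde C$ form the dg vertex algebra
$$C=(V\otimes\mathrm{SF})^G,$$
where $\mathrm{SF}$ is generated by $b$ and $\partial c$. These algebras have $Q$-closed conformal vectors and finite dimensional weight spaces. They define chiral algebras on $X$.

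Let $B$ be a dg chiral algebra, and let $W$ be a tensor product of $B$-modules at a nonempty finite set $\Sigma\subset X$. Choose a non-unital commutative dg algebra $\mathcal R\to\mathcal O$ on $X\setminus\Sigma$ which is a projective resolution of $D$-modules. Write $\mathrm{Conf}_n$ for the configuration space of $X\setminus\Sigma$. Chiral homology [BD04, §4.2] is computed by
$$C^{\rm ch}(B;W)=\bigoplus_{n\ge0}\Big(\Gamma\big(\mathrm{Conf}_n,\;B[1]^{\boxtimes n}\otimes_D\mathcal R^{\boxtimes n}\big)\otimes W\Big)_{S_n}.\tag{2.1.1}$$
The differential is the internal one, plus the residues along $z_i=z_j$ and $z_i\in\Sigma$. The increasing filtration by $n$ shows that termwise quasi-isomorphisms are quasi-isomorphisms. Unless stated otherwise, $\Sigma=\{x\}$.

We use three facts from [BD04, §§4.4, 4.5, 4.8]. They are natural and hold in families.

* **(F1)** Inserting the vacuum module at a further point does not change chiral homology.
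* **(F2)** A closed de Rham section of $B$ over $X\setminus\Sigma$ acts on $B$ and $W$. The induced action on (2.1.1) is null-homotopic, by insertion of that section.
* **(F3)** Let $B$ be the chiral Weyl algebra of a graded vector superbundle $E$ with an $\omega_X$-valued pairing, possibly degenerate. Then $C^{\rm ch}(B;W)$ is quasi-isomorphic to the Koszul complex $\mathrm{Sym}(\Gamma(X\setminus x,E)[1])\otimes W$, compatibly with PBW filtrations.

## 2.2. The derived centre

*Definition* 2.2.1. For dg $C$-modules $W_1,W_2$ at $0\in\mathbb A^1$, let $\mathrm{Ext}_C^\bullet(W_1,W_2)$ be the cohomology of the chiral Chevalley–Eilenberg complex
$$\prod_{n\ge0}\mathrm{Hom}_{D_{\mathbb A^n}}\big(j_*\big((C\otimes\mathcal R)[1]^{\boxtimes n}\big)\otimes W_1,\ \delta_0\otimes W_2\big)^{S_n}.\tag{2.2.1}$$
Here $j:\mathrm{Conf}_n(\mathbb G_m)\to\mathbb A^n$ is the inclusion, and $\delta_0$ is the delta module at the origin. Put $Z=\mathrm{Ext}^\bullet_C(C,C)$.

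*Remark* 2.2.2. Each factor computes the derived Hom, because $\delta_0$ is an injective $\mathcal O$-module. So (2.2.1) is the mapping complex in the $\infty$-category of chiral modules, in the formalism of [FG11]. It is not Yoneda Ext in the semisimple category considered in [ADS26].

*Proposition* 2.2.3. For a dg $C$-module $W$ on which $L_0$ is semisimple, there is a natural isomorphism
$$\mathrm{Ext}^i_C(W,C)\cong H^{-i}\big(C^{\rm ch}(C;W)\big)^*.$$

*Proof.* We first show that $C$ is isomorphic to its contragredient $C'$. The algebra $V\otimes\mathrm{SF}$ is simple, its weight zero space is $\mathbb C$, and $L_1$ kills its weight one space. Hence the projection $\varphi$ to weight zero is a translation invariant vector of the contragredient, and $a\mapsto a_{(-1)}\varphi$ is a $G$-equivariant isomorphism onto the contragredient. On invariants it commutes with $Q$, since $\varphi|_C$ is closed.

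The complex (2.2.1) is the direct sum of the maps of weight zero and the maps with no component of weight zero. Let $e$ be the de Rham section of $C$ given by the conformal vector and the vector field $t\partial_t$, lifted to $C\otimes\mathcal R$ in weight zero. It acts null-homotopically, by the Cartan formula as in (F2). On the cohomology of each factor of (2.2.1) it acts by the weight operator. Its action on the second summand is therefore both a quasi-isomorphism and null-homotopic, so that summand is acyclic. For the same reason, the nonzero weight parts of $C^{\rm ch}(C;W_0\otimes C'_\infty)$ are acyclic.

The module $\delta_0\otimes C$ is the graded dual of $\mathbb C[z_1,\dots,z_n]\otimes C'$. By tensor-Hom adjunction, the weight zero part of (2.2.1) is dual to the weight zero part of $C^{\rm ch}(C;W_0\otimes C'_\infty)$. The term of the differential which acts on the target becomes the residue at $\infty$. Now apply $C'\cong C$ and (F1). $\square$

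## 2.3. Equivariant parameters

Consider the Cartan model
$$C_{\rm eq}=\big(\tilde C\otimes\mathrm{Sym}(\mathfrak g^*[-2])\big)^G,\qquad d=Q-\textstyle\sum_a\phi^a\,b(\xi_a),$$
where $\xi_a$ and $\phi^a$ are dual bases of $\mathfrak g$ and $\mathfrak g^*$. It is a dg $C$-module with a commuting action of $H=\mathrm{Sym}(\mathfrak g^*[-2])^G$.

*Lemma* 2.3.1. The maps $C\to C_{\rm eq}$ and $C_{\rm eq}\otimes^L_H\mathbb C\to\tilde C$ are quasi-isomorphisms of $C$-modules.

*Proof.* Work in one conformal weight. The operator $\sum\phi^ab(\xi_a)$ is the Koszul differential pairing the $\phi^a$ with the zero modes of $c$. This proves the first claim.

By Kostant's theorem $C_{\rm eq}$ is free over $H$. The second map sets $\phi=0$, and is defined for any finite dimensional $G$-differential complex. Both of its sides are exact functors of that complex and preserve quasi-isomorphisms. Canonical truncations are stable under the contractions. So we reduce to the trivial module, for which the map is $H\otimes_H\mathbb C=\mathbb C$. $\square$

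Thus $H$ maps to $\mathrm{Ext}^\bullet_C(C_{\rm eq},C_{\rm eq})=Z$. This is the $H$-algebra structure used in Section 1.3. We will determine $Z$ by computing $C^{\rm ch}(C;\tilde C)$.

# 3. LOCAL COHOMOLOGY ON THE STACK OF BUNDLES

Sections 3.1 and 3.2 give genus zero forms of results of [TW09] and [Tel98]. Section 3.3 introduces the matter sheaves, and Section 3.4 proves the uniform estimate. Everything in this section holds over any algebraically closed field of characteristic zero.

## 3.1. Strata and weights

Write $\mathrm{Bun}=\mathrm{Bun}_G(X)$. The letter $U$ denotes a nonempty quasi-compact open substack. Let $\pi:\mathbf B\to\mathrm{Bun}$ be the $G[[t]]$-torsor of formal trivializations at $x$, and put $\mathbf U=\pi^{-1}U$.

The strata of $\mathrm{Bun}$ are the classifying stacks of the groups $\mathrm{Aut}(P_\mu)$, for $\mu$ dominant. Here $P_\mu$ sends a weight $\chi$ to $\mathcal O(\chi(\mu))$. The group $\mathrm{Aut}(P_\mu)$ has Levi factor $L_\mu$. Its nilradical and the normal space to the stratum are
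$$\mathfrak u_\mu=\bigoplus_{\alpha(\mu)>0}H^0(\mathcal O(\alpha(\mu)))\otimes\mathfrak g_\alpha,\qquad \nu_\mu=\bigoplus_{\alpha(\mu)>0}H^1(\mathcal O(-\alpha(\mu)))\otimes\mathfrak g_{-\alpha}.$$
The codimension is $d_\mu=h_{\mathfrak g}(\mu)-\dim\mathrm{Fl}_\mu$. It is positive for $\mu\ne0$, since $G$ has no nonzero minuscule coweights.

For a quasi-coherent complex $\mathcal F$, write $\mathcal F_\mu$ for its derived fibre at $P_\mu$. Write $\Gamma_\mu(\mathcal F)$ for its cohomology with supports in the stratum. The order of pole gives an exhaustive increasing filtration of $\Gamma_\mu(\mathcal F)$, with graded pieces the Lie algebra cochain complexes
$$\big(\Lambda^\bullet\mathfrak u_\mu^*\otimes\mathcal F_\mu\otimes\det\nu_\mu\otimes\mathrm{Sym}^j\nu_\mu\big)^{L_\mu}[-d_\mu],\qquad j\ge0.\tag{3.1.1}$$
For $U\subset U'$, the fibre of $R\Gamma(U',\mathcal F)\to R\Gamma(U,\mathcal F)$ is a finite extension of the $\Gamma_\mu(\mathcal F)$ with $P_\mu\in U'\setminus U$.

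Choose one coweight in each face of the hyperplane arrangement defined by the roots and the weights of $M$. Let $\xi_\mu$ be the chosen coweight in the face of $\mu$. There are finitely many of these. Say that $\mathcal F$ has *width at most $w$* if, for every $\mu$, all $\xi_\mu$-weights of $H^\bullet(\mathcal F_\mu)$ are at most $w$.

*Lemma* 3.1.1. If $\mathcal F$ has width at most $w$ and $d_\mu>w$, then $\Gamma_\mu(\mathcal F)=0$. In particular $R\Gamma(U,\mathcal O)=\mathbb C$.

*Proof.* All $\xi_\mu$-weights of $\mathfrak u_\mu^*$ and $\nu_\mu$ are at most $-1$, so (3.1.1) is acyclic. For $\mathcal F=\mathcal O$, only the open stratum $BG$ contributes. $\square$

## 3.2. Functions on bundles with level structure

*Lemma* 3.2.1. Fix a nonempty finite subset of $X$. Let $\tilde U$ classify bundles in $U$ with formal trivializations at these points. Let $e(U)$ be the codimension of $\mathrm{Bun}\setminus U$. Then the cone of $\mathbb C\to R\Gamma(\tilde U,\mathcal O)$ lies in degrees $\ge e(U)-1$.

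*Proof.* Let $i\le e(U)-2$. By smoothness at finite level, $R^i=H^i(\tilde U,\mathcal O)$ is unchanged when $\tilde U$ is replaced by a larger quasi-compact open set. Hence the loop group at each marked point acts on $R^i$. Every parahoric subgroup acts algebraically, since it preserves such an open set.

An Iwahori eigenvector in a representation with this property has a weight which is dominant for all affine simple roots at level zero. That weight is zero. So the vector is fixed by the minimal parahorics, and hence by the loop group. Apply this to the quotient of $R^i$ by its invariants. An invariant vector in that quotient lifts to an invariant vector, since the loop group is perfect. So the quotient is zero and $R^i$ is a trivial representation.

We have $H^\bullet(G[[t]],\mathbb C)=\mathbb C$ by [GL76]. Descent along $\tilde U\to U$ therefore gives $R^i=H^i(U,\mathcal O)$, and Lemma 3.1.1 applies. $\square$

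## 3.3. The matter sheaves

Twisting by a bundle $P$ gives a chiral algebra $V_P$. Its chiral homology, with the vacuum module at $x$, is a quasi-coherent complex $\mathcal L$ on $\mathrm{Bun}$. By (F3) it has a PBW filtration with
$$\mathrm{gr}\,\mathcal L=\mathrm{Sym}\big(R\Gamma(X,M_P(-1))[1]\big).$$

*Lemma* 3.3.1. The fibre $\mathcal L_\mu$ is one dimensional and lies in degree $-h_M(\mu)$.

*Proof.* Put $H^i=H^i(X,M_{P_\mu}(-1))$, so that $H^1=(H^0)^*$. A complement to $H^0$ in $\Gamma(X\setminus x,M_{P_\mu}(-1))$ acts freely on $V$. The coinvariants are $\mathrm{Sym}(H^1)$, on which $H^0$ acts by derivations. The even part of $H^0$ has dimension $h_M(\mu)$, and contributes its top Koszul homology by the Poincaré lemma. The odd part acts freely with one dimensional coinvariants, and contributes in degree zero. $\square$

From now until the end of Section 5.1, fix a positive half $M'$, with orthogonal complement $M''$. Write $V=V'\otimes V''$. Let $\mathcal L'$ be the complex attached to $V'$, with PBW filtration $F_p\mathcal L'$. For $q=(q_1,q_2)$, put
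$$\mathcal F^q=\mathrm{Sym}^{q_1}\big(R\Gamma(X,M''_P(-1))[1]\big)\otimes\mathrm{Sym}^{q_2}\big(R\Gamma(X,\mathfrak g_P)[2]\big).$$
This complex lies in degrees $\le0$ and has finite width $w_q$.

## 3.4. Estimates at the critical level

*Proposition* 3.4.1. There is a constant $c_0$ such that, for all $p$, $q$ and $\mu$,
$$\Gamma_\mu(F_p\mathcal L'\otimes\mathcal F^q)\in D^{\le-\delta(\mu)+c_0+w_q}.$$

*Proof.* Put $H^i=H^i(X,M'_{P_\mu}(-1))$ and $h=h_{M'}(\mu)=\dim H^0$. Then
$$(\mathrm{gr}\,\mathcal L')_\mu=\bigoplus_a\det H^0\otimes\Lambda^aH^1\otimes\mathrm{Sym}\,H^1\,[h-a].$$
The trace form of $M'$ is $\kappa$, so the weight of $\det H^0\otimes\det\nu_\mu$ is
$$\sum_{\chi(\mu)>0}\chi(\mu)\chi-\sum_{\alpha(\mu)>0}(\alpha(\mu)-1)\alpha=\sum_{\alpha(\mu)>0}\alpha.$$
Its value on $\xi_\mu$ is at most $c_0:=\max_\mu h_{\mathfrak g}(\xi_\mu)$.

The $\xi_\mu$-weights of $H^1$, $\mathfrak u_\mu^*$ and $\nu_\mu$ are at most $-1$. So an invariant in (3.1.1) involving $\Lambda^aH^1\otimes\Lambda^l\mathfrak u_\mu^*$ has $a+l\le c_0+w_q$. Its degree is at most $d_\mu-h+a+l$, and $d_\mu\le h_{\mathfrak g}(\mu)$. $\square$

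It remains to remove the dependence on $q$. For a $G$-module $E$, let $E_x$ be the vector bundle on $\mathrm{Bun}$ with fibres $(E_P)_x$. The next lemma uses the action of the critical centre by differential operators, as in [BD99].

*Lemma* 3.4.2. If $E$ is irreducible and nontrivial, then $R\Gamma(U,\mathcal L'\otimes E_x)=0$ for all $U$. Hence $\Gamma_\mu(\mathcal L'\otimes E_x)=0$ for all $\mu$.

*Proof.* Since $U$ has finite cohomological dimension, we may replace $\mathcal L'$ by one of its cohomology sheaves. Let $\mathcal M$ be the pullback of that sheaf to $\mathbf U$.

The affine algebra $\hat{\mathfrak g}$ acts on $\mathcal M$ at the critical level $-\kappa/2$, through its action on $V'$ and by regluing at $x$. The stabilizers of the regluing action form the sheaf $\mathfrak g_{\rm out}=\Gamma(X\setminus x,\mathfrak g_P)$. The currents of $V'_P$ lift $\mathfrak g_{\rm out}$ to the central extension. By (F2), this lift kills $\mathcal M$.

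Using bases dual under $\kappa$, consider the central Sugawara element
$$S_0=\sum_aJ^a_0J_{a,0}+2\sum_a\sum_{n>0}J^a_{-n}J_{a,n}.$$
We claim that $S_0$ kills $\mathcal M$. A local section $m$ is killed by $t^k\mathfrak g[[t]]$ for large $k$. Let $I_k$ be the critical module induced from the trivial module of that subalgebra. Then $m$ defines a map
$$\mathcal D_k:=(\mathcal O_{\mathbf U}\otimes I_k)_{\mathfrak g_{\rm out}}\to\mathcal M,\qquad 1\mapsto m.$$
For large $k$, the intersection $\mathfrak g_{\rm out}\cap t^k\mathfrak g[[t]]$ is zero at every point of $\mathbf U$. By PBW, $\mathcal D_k$ is then filtered by vector bundles.

The section $S_0\cdot1$ of $\mathcal D_k$ is $G[[t]]$-invariant. It vanishes at the trivialized trivial bundle, where $\mathfrak g_{\rm out}=\mathfrak g[t^{-1}]$, because each term of $S_0$ begins with an element of $\mathfrak g[t^{-1}]$. (The lift of this perfect Lie algebra is the standard one.) The $G[[t]]$-orbit of that point is open and dense. So the section is zero, which proves the claim.

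Thus $S_0$ kills each $H^j(\mathbf U,\mathcal M)$. By Shapiro's lemma, $H^\bullet(G[[t]],H^j(\mathbf U,\mathcal M)\otimes E)$ is Ext from the Weyl module of $E^*$ to $H^j(\mathbf U,\mathcal M)$, in the category of $G[[t]]$-integrable critical modules. On that Weyl module $S_0$ is the nonzero Casimir eigenvalue of $E$. So these groups vanish, and the lemma follows by descent. $\square$

*Proposition* 3.4.3. For all $q$ and $\mu$,
$$\Gamma_\mu(\mathcal L'\otimes\mathcal F^q)\in D^{\le-\delta(\mu)+c_0}.$$

*Proof.* Let $E_1,\dots,E_n$ be finite dimensional $G$-modules. Apply $\Gamma_\mu$ to $\mathcal L'\otimes(\boxtimes_iE_{i,P})$ relatively over $X^n$, and call the result $\mathcal G$. The relative version of (3.1.1) has perfect terms by Lemma 3.3.1, applied to $M'$. These terms vanish for large $j$ by weights. So $\mathcal G$ is perfect.

By Lemma 3.4.2, the fibre of $\mathcal G$ at $(x,\dots,x)$ is $\Gamma_\mu(\mathcal L')\otimes(\bigotimes_iE_i)^G$. This lies in degrees $\le-\delta(\mu)+c_0$, by Proposition 3.4.1 with $q=0$.

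The construction of $\mathcal G$ is invariant under translations of the affine line $X\setminus x$. Every nonempty closed translation invariant subset of $X^n$ contains $(x,\dots,x)$. Apply this to the support of the top cohomology sheaf of $\mathcal G$. Nakayama's lemma gives $\mathcal G\in D^{\le-\delta(\mu)+c_0}$.

The same bound then holds for $R\Gamma(X^n,\mathcal G\otimes\ell)[n]$, for any line bundle $\ell$. Take $n=q_1+q_2$, with $q_1$ of the $E_i$ equal to $M''$ and the others equal to $\mathfrak g$. By the Künneth formula, $\Gamma_\mu(\mathcal L'\otimes\mathcal F^q)$ is a summand of such a complex shifted by $[q_2]$. $\square$

# 4. LOCALIZATION OF THE BRST COMPLEX

In Section 4.1 we map $C^{\rm ch}(C;\tilde C)$ to the sections of a complex of sheaves $\mathcal T$ on $\mathbf B$. Section 4.2 shows that this map is a quasi-isomorphism in the limit over $U$. Section 4.3 computes the contribution of each stratum.

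## 4.1. The comparison map

Consider the scheme over $X^n$ classifying points $(z_i)$, a bundle, and a trivialization on the formal neighbourhood of $\{x,z_1,\dots,z_n\}$. It maps to $\mathbf B$. For an affine open $S\subset\mathbf B$, let $\mathcal O_{S,n}$ be the sheaf on $X^n$ of functions on the preimage of $S$.

This is an $\mathcal O$-flat left $D$-module. Its restriction to $z_i=z_j$ or to $z_i=x$ is $\mathcal O_{S,n-1}$. We may therefore tensor $\tilde C^{\boxtimes n}$ with $\mathcal O_{S,n}$ in the formula (2.1.1) for $C^{\rm ch}(\tilde C;\tilde C)$, and the residue maps remain defined.

The Lie algebra $\mathfrak L_n$ of $\mathfrak g$-valued functions on the punctured formal neighbourhood acts on $\mathcal O_{S,n}$ by regluing, at level zero. Replace $Q$ by the BRST differential of the tensor product. The added term is the canonical element of $\mathfrak L_n^*\hat\otimes\mathfrak L_n$, with $\mathfrak L_n^*$ acting through the ghosts $c$. This element is horizontal and is defined over all of $X^n$. So the new $Q$ commutes with the residue maps.

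*Definition* 4.1.1. Let $\mathcal T(S)$ be the subcomplex of elements which are $\mathfrak g$-basic at each moving point $z_i$. No condition is imposed at $x$.

The residue along $z_i=z_j$ preserves this condition, since it commutes with the diagonal constant subalgebra at those two points. The terms of $\mathcal T$ are quasi-coherent, although its differential is not $\mathcal O$-linear. We compute $R\Gamma(\mathbf U,\mathcal T)$ by a finite affine Čech cover. The constant functions give maps, compatible with restriction,
$$\epsilon_U:C^{\rm ch}(C;\tilde C)\to R\Gamma(\mathbf U,\mathcal T).$$

## 4.2. The comparison theorem

Put $\delta(U)=\min\{\delta(\mu):P_\mu\notin U\}$. Since $\delta$ is piecewise linear and positive, $\delta(U)\to\infty$ as $U$ grows.

*Theorem* 4.2.1. The fibre of $\epsilon_U$ lies in degrees $\le-\delta(U)+c_0+\dim\mathfrak g$.

*Proof.* Filter both sides by the total number of $b$'s. Then filter the associated graded by the total PBW degree in $V''$. Both filtrations are increasing, exhaustive and bounded below. So it suffices to prove the bound for each graded piece $\epsilon^q_U$. Here $q_1$ is the degree in $V''$ and $q_2$ is the number of $b$'s. This piece has a further filtration $F_p$, by PBW degree in $V'$.

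*Step 1: the target.* In the associated graded, $Q$ becomes a Chevalley cochain differential. It is that of $(\mathfrak g[[t]],\mathfrak g)$ at each $z_i$ and that of $\mathfrak g[[t]]$ at $x$. The coefficients are $\mathcal O_{S,n}$, tensored at each point with
$$B=V'\otimes\mathrm{gr}\,V''\otimes\Lambda\big(\mathfrak g((t))/\mathfrak g[[t]]\big).$$

Over $\mathrm{Conf}_n$, the sheaf $\mathcal O_{S,n}$ consists of functions on a $G[[t]]^n$-torsor over an affine scheme. So at the $z_i$ there is no higher cohomology. The invariants form the chiral chain complex of the twisted algebra $B_P$.

The cochains at $x$ give the relative de Rham complex $\Omega=\pi_*\Omega^\bullet_{\mathbf B/\mathrm{Bun}}$. Its cohomology sheaves are $H^i(G)\otimes\mathcal O$, for $0\le i\le\dim\mathfrak g$. By (F3), the target of $F_p\epsilon_U^q$ is therefore
$$R\Gamma(U,F_p\mathcal L'\otimes\mathcal F^q\otimes\Omega),\tag{4.2.1}$$
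naturally in $p$ and $U$.

*Step 2: for fixed $p$ and $q$, the map $F_p\epsilon^q_U$ is a quasi-isomorphism for large $U$.* We check this for each $n$, before applying $\otimes_D\mathcal R^{\boxtimes n}$. We then have an $\mathcal O$-linear map of complexes of flat modules on the smooth variety $\mathrm{Conf}_n$. So it suffices to check its fibres at all geometric points.

Such a fibre is a filtered union of maps
$$C^\bullet(\mathfrak g[[t]]^{n+1},\mathfrak g^n;E)\to C^\bullet\big(\mathfrak g[[t]]^{n+1},\mathfrak g^n;E\otimes R\Gamma(\tilde U,\mathcal O)\big).\tag{4.2.2}$$
Here $E$ is a finite dimensional $G[[t]]^{n+1}$-module. Its weights under the diagonal torus are sums of at most $p+q_1+q_2$ weights of $M\oplus\mathfrak g$. The associated bundle $E_P$ on $\mathrm{Bun}$ thus has width at most some $w$ depending only on $p$ and $q$.

The target of (4.2.2) is $R\Gamma(U,E_P\otimes\Omega)$. By Lemma 3.1.1, it is independent of $U$ once $e(U)>w$. By Lemma 3.2.1, the cone of (4.2.2) lies in degrees $\ge e(U)-1$. Since $e(U)$ can be made arbitrarily large, the cone is zero whenever $e(U)>w$.

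*Step 3: the union over $p$.* Choose $U'\supset U$ large enough for Step 2. By (4.2.1), the fibre of $F_p\epsilon_U^q$ is an extension of the complexes $\Gamma_\mu(F_p\mathcal L'\otimes\mathcal F^q\otimes\Omega)$ with $P_\mu\in U'\setminus U$. Proposition 3.4.1 bounds these independently of $p$. Hence, for every $U$,
$$\mathrm{fib}(\epsilon_U^q)\in D^{\le-\delta(U)+c_0+w_q+\dim\mathfrak g}.\tag{4.2.3}$$

*Step 4: uniformity in $q$.* Now choose $U'\supset U$ with $\delta(U')\ge\delta(U)+w_q$. By (4.2.3), the fibre of $\epsilon^q_{U'}$ satisfies the bound required for $U$. The fibre of $\epsilon_U^q$ is built from it and finitely many complexes $\Gamma_\mu(\mathcal L'\otimes\mathcal F^q\otimes\Omega)$ with $P_\mu\notin U$. These satisfy the bound by Proposition 3.4.3. $\square$

## 4.3. The contribution of a stratum

*Proposition* 4.3.1. The cohomology of $\mathcal T$ with supports over the stratum of $P_\mu$ is
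$$H^\bullet(\mathrm{Fl}_\mu)\,[\,h_M(\mu)-2d_\mu-\dim\mathfrak g\,].$$

*Proof.* Choose $U$ in which the stratum is closed. Choose $k$ so large that bundles in $U$ trivialized modulo $t^k$ form a smooth variety $Y$. It has dimension $(k-1)\dim\mathfrak g$. Regard $\mathcal T$ as a complex of sheaves on $Y$.

Let $\mathcal T'\subset\mathcal T$ consist of the elements which are basic for $\mathfrak g[[t]]$ at each $z_i$ and for $t^k\mathfrak g[[t]]$ at $x$. The residue at $z_i=x$ preserves this condition, since an element of $t^k\mathfrak g[t]$ is also regular at $z_i$. The same reasoning applies along $z_i=z_j$.

Use the ghost vacuum at $x$ adapted to $t^k\mathfrak g[[t]]$, which has degree $k\dim\mathfrak g$. Filtering each term by the number of $b$'s, as in Step 1 above, shows that $\mathcal T'\to\mathcal T$ is a quasi-isomorphism.

The complex $\mathcal T'[k\dim\mathfrak g]$ consists of chiral chains built from $V$ and $b$ alone. Its module at $x$ is the twist of $V\otimes\Lambda(\mathfrak g((t))/t^k\mathfrak g[[t]])$. It is a bicomplex: the chiral differential preserves the number $m$ of $b$'s, and $Q$ lowers $m$ by one. We have
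$$T_Y=\mathfrak g((t))\big/\big(\mathfrak g_{\rm out}\oplus t^k\mathfrak g[[t]]\big).$$
So by (F3), the $m$-th column is quasi-isomorphic to $\mathcal L\otimes\Lambda^mT_Y[m]$. Its classes are locally represented by chains with all the $b$'s at $x$. On such chains $[Q,f]$ is contraction with $df$, for $f\in\mathcal O_Y$.

Take sheaf local cohomology along the preimage $i:Y_\mu\hookrightarrow Y$ of the stratum. By Lemma 3.3.1, the local cohomology of $\mathcal L$ is a single sheaf $\mathcal H$, in degree $d_\mu-h_M(\mu)$. Its sections killed by the ideal of $Y_\mu$ form a line bundle on $Y_\mu$.

The bicomplex thus reduces to $\mathcal H\otimes\Lambda^\bullet T_Y$, with a differential satisfying $Q^2=0$ and $[Q,f]=\iota_{df}$. Such a differential is the Spencer differential of a right $D$-module structure on $\mathcal H$.

An element $\xi\in\mathfrak g[[t]]$ acts by $[Q,b(\xi)]$, and $b(\xi)$ is exterior multiplication by its vector field. So $\mathcal H$ is strongly equivariant for $G(\mathbb C[t]/t^k)$. This group acts transitively on $Y_\mu$, with connected stabilizer $\mathrm{Aut}(P_\mu)$. Kashiwara's equivalence now gives $\mathcal H\cong i_+\Omega^{\rm top}_{Y_\mu}$.

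The Spencer complex of this module has cohomology $H^\bullet(Y_\mu)[\dim Y_\mu]$, and $Y_\mu$ is homotopy equivalent to $\mathrm{Fl}_\mu$. The total shift is
$$\dim Y_\mu+h_M(\mu)-d_\mu-k\dim\mathfrak g=h_M(\mu)-2d_\mu-\dim\mathfrak g.\qquad\square$$

*Corollary* 4.3.2. The cohomology of $C^{\rm ch}(C;\tilde C)$ is bounded above and finite dimensional in each degree. It lies in degrees of the parity of $\dim\mathfrak g$. Its dual has Poincaré series
$$s^{-\dim\mathfrak g}\sum_\mu s^{2\Delta(\mu)}P_s(\mathrm{Fl}_\mu).$$

*Proof.* Modulo $2$ we have
$$h_M(\mu)\equiv\tfrac12\mathrm{tr}_{M_{\bar0}}(\mu^2)=\kappa(\mu,\mu)+\tfrac12\mathrm{tr}_{M_{\bar1}}(\mu^2).$$
The first term on the right is even. The second is even because $\mu$ lifts to the spin group of $M_{\bar1}$.

So all strata contribute in the same parity, and their contributions to $R\Gamma(\mathbf U,\mathcal T)$ add. The top degree of the contribution of $\mu$ is $\dim\mathfrak g-2\Delta(\mu)$. Now apply Theorem 4.2.1 and Poincaré duality on $\mathrm{Fl}_\mu$. $\square$

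# 5. THE DERIVED CENTRE AND THE COULOMB BRANCH

We now deduce the main theorems and check their hypotheses in examples.

## 5.1. The monopole formula

*Proof of Theorem* 1.3.2. Write $H=\mathbb C[f_1,\dots,f_r]$. The degrees $e_j$ of the $f_j$ are even, and $\sum_j(e_j-1)=\dim\mathfrak g$. Put
$$K_0=C^{\rm ch}(C;C_{\rm eq}),\qquad K_j=\mathrm{cone}\big(f_j:K_{j-1}[-e_j]\to K_{j-1}\big).$$
By Proposition 2.2.3 and Lemma 2.3.1, $Z$ is dual to $H^\bullet(K_0)$, and $K_r\simeq C^{\rm ch}(C;\tilde C)$.

Each weight space of $C_{\rm eq}$ has bounded cohomology, so inverting any $f_j$ makes $C_{\rm eq}$ acyclic. The same then holds for all the $K_i$. Thus $f_j$ acts locally nilpotently on their cohomology.

We show by descending induction that $H^\bullet(K_j)$ is bounded above and lies in degrees of parity $j$. For $j=r$ this is Corollary 4.3.2. Consider the exact sequence
$$H^i(K_{j-1})\to H^i(K_j)\to H^{i+1-e_j}(K_{j-1})\xrightarrow{f_j}H^{i+1}(K_{j-1}).$$
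It shows that $\ker f_j$ is bounded above and has parity $j-1$. Some power of $f_j$ sends any nonzero homogeneous class to a nonzero element of $\ker f_j$. This completes the induction.

The first arrow now vanishes by parity, so $f_j$ is surjective on $H^\bullet(K_{j-1})$. Dually, $f_1,\dots,f_r$ is a regular sequence on the bounded below module $Z$. Hence $Z$ is free over $H$, and Corollary 4.3.2 gives
$$P_s\big(Z/(f_1,\dots,f_r)Z\big)=\sum_\mu s^{2\Delta(\mu)}P_s(\mathrm{Fl}_\mu).$$
Finally, $P_s(BG)P_s(\mathrm{Fl}_\mu)=P_s(BL_\mu)$. $\square$

## 5.2. The action map

Let $M=T^*N$ and $A=A(G,N)$. We use two results of [BFN18, §2 and §5].

* $A$ is a free $H$-module. As a graded vector space it is $\bigoplus_\mu H^\bullet(BL_\mu)[-2\Delta(\mu)]$.
* $A\otimes_H\mathbb C(\mathfrak t)$ is the group algebra of the coweight lattice over $\mathbb C(\mathfrak t)$. On its basis $r^\lambda$ we have $\{f,r^\lambda\}=(\partial_\lambda f)r^\lambda$ for $f\in H$, up to an overall sign convention. The subalgebra $H$ is Poisson commutative.

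*Proposition* 5.2.1. Suppose $M$ has a positive half. Then every homomorphism $A\to Z$ of graded $H$-algebras whose kernel is stable under $\{H,-\}$ is an isomorphism.

*Proof.* Let $I$ be the kernel. Since $Z$ is free over $H$, we have $I\cap H=0$.

The operators $\{f,-\}$ are diagonal in the basis $r^\lambda$. Their joint eigenvalues are distinct, because $\mathfrak t\to\mathrm{Spec}\,H$ is generically étale. If $I\neq0$, it follows that $I\otimes_H\mathbb C(\mathfrak t)$ contains some $r^\lambda$, which is a unit. This would force $I\cap H\ne0$.

So the map is injective. By Theorem 1.3.2, its source and target have the same finite dimension in each degree. $\square$

The action of [But20, Theorem 17.0.15] amounts to a morphism of factorization $\mathbb E_1$ algebras
$$\mathcal A(G,N)\to\mathrm{HC}^\bullet(\mathcal D^{\rm ch}(N/G));$$
see [But20, §1.4.2]. The fibre of the target is the endomorphism complex of the vacuum module, and $\Theta$ is the induced map on the cohomology of fibres. We use two features of this construction.

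First, $\Theta$ preserves the bracket of degree $-2$, because that bracket is defined by the factorization $\mathbb E_1$ structure. On $A$ it is the bracket of [BFN18], by [But20, Theorem 1.4.1]. So $\ker\Theta$ is a Poisson ideal.

Second, $H\subset A$ is the algebra of $G[[t]]$-equivariant endomorphisms of the delta module of $N[[t]]$. It acts by functoriality of equivariant semi-infinite cohomology, that is, through the equivariant parameters of Section 2.3. So $\Theta$ is $H$-linear.

*Proof of Theorem* 1.3.3. Part (1) now follows from Proposition 5.2.1.

For (2), suppose $\Delta(\mu)\le0$ for some dominant $\mu\ne0$. The ring $H^\bullet(BL_\mu)$ is nonzero in every nonnegative even degree. So every positive even multiple of $\mu$ contributes to $A^0$, and $A^0$ has countably infinite dimension. By Proposition 2.2.3, which needs no positive half, $Z^0$ is the dual of a vector space. Its dimension is therefore finite or uncountable.

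For (3), the trace form of $M'$ is $\kappa$, and $\delta=\Delta$. So $M'$ is a positive half exactly when the theory is good. Apply (1) and (2). $\square$

## 5.3. Examples

*Example* 5.3.1. For $SL_n$, take $M'=T^*(\mathbb C^n)^{\oplus n}$. Its trace form is $\kappa$, and
$$\delta(\mu)=n\sum_i|\mu_i|-\sum_{i<j}|\mu_i-\mu_j|\ge\sum_i|\mu_i|.$$
For $Sp_{2n}$, take $M'=T^*(\mathbb C^{2n})^{\oplus(n+1)}$. Its trace form is $\kappa$, and $\delta(\mu)=\sum_i2i\,\mu_i$ for dominant $\mu$. Both are positive halves.

*Example* 5.3.2. In each row below, the trace form of $M'$ is $\kappa$. Let $\sigma$ be the sum of the weights of $M'$ of positive height, so that $h_{M'}(\mu)\ge\sigma(\mu)$. Coordinates refer to the simple roots in Bourbaki's order.

| $G$ | $M'$ | $\sigma$ | $2\rho$ |
|---|---|---|---|
| $G_2$ | $T^*\mathbf 7^{\oplus2}$ | $(16,8)$ | $(10,6)$ |
| $E_6$ | $T^*\mathbf{27}^{\oplus2}$ | $(20,24,36,48,36,20)$ | $(16,22,30,42,30,16)$ |
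| $E_7$ | $\mathbf{56}^{\oplus3}$ | $(36,57,72,108,87,60,33)$ | $(34,49,66,96,75,52,27)$ |

All coordinates of $\sigma-2\rho$ are positive. Since $h_{\mathfrak g}=2\rho$ on dominant coweights, $M'$ is a positive half of $M'\oplus M'$.

*Example* 5.3.3. For $Sp_{2n}$ with $2n+2$ flavours, the cohomology of $C$ is the simple affine vertex algebra $L_{-2n}(\mathfrak{so}_{4n+4})$, in degree zero [ADS26]. Its derived centre is therefore the Coulomb branch algebra of that theory. For $n=1$, Theorem 1.3.2 gives
$$\sum_is^i\dim\mathrm{Ext}^i_{L_{-2}(\mathfrak{so}_8)}(\mathrm{vac},\mathrm{vac})=\frac1{1-s^4}+\sum_{m\ge1}\frac{s^{4m}}{1-s^2}=\frac{1+s^6}{(1-s^4)^2}.$$
This is the Hilbert series of the Kleinian singularity of type $D_4$.
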